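\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\Qbar}{\overline{\QQ}}
\newcommand{\Kab}{K^{\mathrm{ab}}}
\newcommand{\Kcyc}{K^{\mathrm{cyc}}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\Nm}{\operatorname{N}}

\title[Degrees of PCF maps over infinite extensions]{Degrees of postcritically finite rational maps over infinite Galois extensions of number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
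We prove that the degree over $\Kab$ of a post-critically finite point in the moduli space of rational maps of degree $d\geq 2$, flexible Latt\`es maps aside, grows at least like a fixed power of its degree over $\QQ$. The same bound holds over a class of Galois extensions which need not be virtually abelian. In particular, only finitely many such points are defined over the field generated by all roots of unity and all singular moduli.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A rational map $f(z)\in\CC(z)$ of degree $d\geq 2$ is \emph{post-critically finite (PCF)} if all of its critical points are preperiodic. Apart from the flexible Latt\`es maps, the PCF maps define algebraic points $[f]$ of the moduli space $\mathsf{M}_d$, by Thurston's rigidity theorem~\cite{DH}. Benedetto, Ingram, Jones, and Levy~\cite{BIJL} showed that these points have bounded height, so that only finitely many of them have any given degree over $\QQ$.

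Over an infinite extension of $\QQ$, a height bound no longer gives finiteness. In analogy with a theorem of Ribet~\cite{Ribet} on torsion points, Ingram and Mello~\cite{IM} proved that there are only finitely many monic centred PCF polynomials of degree $d$ over the cyclotomic closure $\Kcyc$ of a number field $K$. Independently, Zhang~\cite{Zhang} proved finiteness for conjugacy classes of PCF polynomials over the maximal abelian extension $\Kab$. Our main result replaces finiteness by a power lower bound on the degree, and it applies to rational maps and to considerably larger fields. For an integer $e\geq 1$, say that a Galois extension $L/K$ has \emph{type $e$} if the $e$th powers in $\Gal(L/K)$ commute with one another and with all commutators.

\begin{theorem}\label{thm:main}
For each $d\geq 2$ there is a $\delta=\delta(d)>0$ with the following property. Let $L$ be a Galois extension of type $e$ of a number field $K$. Then every PCF map $f\in\Qbar(z)$ of degree $d$ which is not a flexible Latt\`es map satisfies
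\[[L([f]):L]\geq c\,[\QQ([f]):\QQ]^{\delta},\]
where $c>0$ depends only on $d$, $K$, and $e$. For $L=\Kab$, the constant $c$ depends only on $d$ and $[K:\QQ]$.

In particular, only finitely many such classes $[f]$ have degree at most a given bound over $L$.
\end{theorem}

The extensions of type $1$ are the abelian ones. So the theorem contains the two finiteness statements above, as well as the corresponding statement for PCF rational maps conjectured in~\cite[\S1.6]{Zhang}, and it gives finiteness over the union of the fields $\Kab$ with $[K:\QQ]$ bounded. If $F/K$ is an abelian extension of exponent $e$, possibly infinite, then $F^{\mathrm{ab}}/K$ has type $e$. When $F$ is the compositum of all quadratic fields, $F^{\mathrm{ab}}$ contains the abelian closure of every quadratic field. Thus only finitely many classes as in the theorem are defined over the field generated by all roots of unity and the $j$-invariants of all CM elliptic curves. Further examples are the extensions whose Galois group has exponent $e$ modulo its centre, which were studied by Amoroso, David, and Zannier~\cite{ADZ} in connection with the Weil height.

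Among related results, Sano~\cite{Sano} has determined the PCF polynomials $z^d+c$ with $c\in\QQ^{\mathrm{ab}}$. Zhang's theorem also gives a gap for the critical height of polynomials over $\Kab$, a question which we do not consider. His proof builds on work of Ji, Song, and Xie~\cite{JSX} on abelian points for a fixed map (see also Ferraguti and Pagano~\cite{FP}). These arguments play Frobenius congruences, of the kind used in~\cite{AD, AZ}, against equidistribution. We retain the congruences, and we borrow from Zhang the idea of trapping the images of a parameter under several powers of one automorphism in a set of bounded size. In place of equidistribution we use an auxiliary function, in the manner of Dobrowolski~\cite{Dob}.

Here is an outline of the proof. Let $f$ be a PCF map whose coefficients generate a field of large degree $D$. Suppose that a Galois conjugate $g$ of $f$ is congruent to a Frobenius twist of $f$ at a proportion at least $D^{-\delta}$ of the places above a small prime $p$. The pigeonhole principle supplies a non-zero function
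\[P(z,w)=\sum_{a,b}\epsilon_{a,b}\prod_{j<r}f^j(z)^{a_j}g^j(w)^{b_j},\qquad \epsilon_{a,b}\in\{0,\pm1\},\quad 0\leq a_j,b_j<d,\]
which is divisible by a large power of $p$ near the graph of Frobenius. At corresponding points of the critical orbits of $f$ and $g$, its values have height $O(r)$, and so they vanish. If $d^r$ is a small power of $D$, then B\'ezout's theorem shows that these relations persist along a curve in parameter space. Some critical orbit grows quickly on that curve, and this forces $P=0$ to contain many consecutive images of a single plane curve under $f\times g$. A study of ramification then leaves only boundedly many possibilities for $g$. The upshot is that powers of Frobenius have large conjugacy classes in the Galois group attached to $f$.

Two further points need attention: we must find a small prime at which the reduction is mostly well behaved, and the conjugacy classes in $\Gal(L/K)$ may be infinite. Both are handled by showing that the field of definition has root discriminant at most $D^{O(1)}$.

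It is natural to hope that finiteness holds over the maximal solvable extension of $K$, and that Theorem~\ref{thm:main} holds with any $\delta<1$. We prove neither statement. The method does not reach the maximal metabelian extension, and the exponent which it produces is very small.

\subsection*{Notation} We fix $\Qbar\subseteq\CC$, and write $h$ for the absolute logarithmic height. Unless otherwise stated, all constants, implied or not, depend only on $d$, and the value of $C$ may change from line to line.

\section{Heights of critical orbits}\label{sec:heights}

Set $m=4d-2$. A point $t\in\mathbb{A}^m$ will record the coefficients of
\[U_t(Z)=Z^d+u_{d-1}Z^{d-1}+\cdots+u_0,\qquad V_t(Z)=v_{d-1}Z^{d-1}+\cdots+v_0,\]
together with numbers $c_1,\dots,c_{2d-2}$. Let $\cT\subseteq\mathbb{A}^m$ be defined by the equations
\[U_t'V_t-U_tV_t'=v_{d-1}\prod_i(Z-c_i),\qquad c_1=0,\qquad c_2=1,\]
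and by the following open conditions: $v_{d-1}\neq0$, the polynomials $U_t$ and $V_t$ are coprime, and the post-critical set of $f_t=U_t/V_t$ has at least five points. The last condition excludes all Latt\`es maps. A point of $\cT$ is determined by a conjugacy class, a choice of fixed point to place at $\infty$, and an ordering of the critical points, so the fibres of $\cT\to\mathsf{M}_d$ have bounded cardinality.

Write $z_{i,k}(t)=f_t^k(c_i)$. We call $t\in\cT(\Qbar)$ \emph{admissible} if $f_t$ is PCF and no $z_{i,k}(t)$ is $\infty$, so that $V_t(z_{i,k}(t))\neq0$ for all $i$ and $k$. The \emph{degree} of $t$ is $[\QQ(t):\QQ]$. We will see in Section~\ref{sec:frob} that it suffices to study admissible points.

Ingram~\cite[Theorem~1]{Ingram} proved that an ample height on $\mathsf{M}_d$ is bounded, away from the Latt\`es maps, by a linear function of the sum of the canonical heights of the critical points. Since $\cT\to\mathsf{M}_d$ has finite fibres, $h(t)$ is in turn bounded by a linear function of the height of $[f_t]$. (This is clear on a dense open subset of each component, where the coordinates of $t$ are algebraic over those of $[f_t]$, and follows in general by Noetherian induction.) Together with the standard estimate of Call and Silverman~\cite{CS}, this gives
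\begin{equation}\label{eq:ingram}
h(t)\leq C\sum_i\hat h_{f_t}(c_i)+C\qquad\text{and}\qquad|\hat h_{f_t}(z)-h(z)|\leq Ch(t)+C
\end{equation}
for all $t\in\cT(\Qbar)$ and $z\in\mathbb{P}^1(\Qbar)$. In particular, for admissible $t$,
\begin{equation}\label{eq:bounded}
h(t)\leq C\qquad\text{and}\qquad h(z_{i,k}(t))\leq C\quad\text{for all }i,k.
\end{equation}

Now let $\Gamma\subseteq\cT^2$ be an irreducible curve over $\Qbar$, with function field $\KK$ and generic point $(s,s')$. We regard curves in $\cT$ as curves in the diagonal. Let $H$ be the usual height on projective spaces over $\KK$, and put $H(\zeta)=H(1:\zeta)$ and $H_\Gamma=H(1:s:s')>0$. The height of a non-zero polynomial over $\KK$ is the projective height of its coefficients. It is additive under products, by Gauss's Lemma, and so it bounds the height of any factor and, in one variable, of any root.

\begin{lemma}\label{lem:growth}
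There is an integer $k_0\geq 0$ such that, for every $\Gamma$ and every $k\geq k_0$, some $i$ satisfies
\[\max\{H(z_{i,k}(s)),H(z_{i,k}(s'))\}>d^{k-k_0}H_\Gamma.\]
\end{lemma}

\begin{proof}
By~\eqref{eq:ingram}, at each point $(t,t')\in\Gamma(\Qbar)$ we have
\[\sum_i\big(h(z_{i,k}(t))+h(z_{i,k}(t'))\big)\geq(C^{-1}d^k-C)h(t,t')-Cd^k.\]
For $\zeta\in\mathbb{P}^1(\KK)$, the ratio $h(\zeta(t,t'))/h(t,t')$ tends to $H(\zeta)/H_\Gamma$ as $h(t,t')\to\infty$ on the curve $\Gamma$. So the $4d-4$ heights in the statement have sum at least $(C^{-1}d^k-C)H_\Gamma$.
\end{proof}

We will use B\'ezout's theorem in the following form. Suppose that a point of $\cT$ or $\cT^2$ is isolated in a subset cut out by polynomials over $\QQ$ of degree at most $\Delta$. Then so are all of its conjugates, and hence its degree over $\QQ$ is at most $(C\Delta)^{2m}$.

Homogeneous iteration gives $f_t^j(Z)=U_j(t,Z)/V_j(t,Z)$, where $U_j,V_j\in\ZZ[t,Z]$ have degree at most $d^j$ in $Z$ and total degree at most $2d^j$. If $z$ and its first $j$ images under $f_t$ are finite, then $V_j(t,z)\neq 0$.

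\begin{lemma}\label{lem:orbit}
If $t$ is admissible of degree $D$, then the union of the critical orbits of $f_t$ has at least $C^{-1}\log D-C$ elements.
\end{lemma}

\begin{proof}
If the union has $n$ elements, then for each $i$ there is a relation $z_{i,k}(t)=z_{i,k'}(t)$ with $k<k'\leq n$. These are equations of degree at most $4d^n$. They cannot all hold along a curve through $t$, by Lemma~\ref{lem:growth}, and so $D\leq(Cd^n)^{2m}$.
\end{proof}

For $r\geq1$ and $a=(a_0,\dots,a_{r-1})\in\{0,\dots,d-1\}^r$, set
\[M_a(t;Z)=\prod_{j=0}^{r-1}f_t^j(Z)^{a_j}.\]
Similar products of iterates were used by M.~Baker~\cite{MBaker}. For a point $t$ of $\cT$ over any field $F$ of characteristic zero, these $d^r$ functions are a basis for $F(Z)$ over $F(f_t^r(Z))$, and so they are linearly independent over $F$. Multiplication by $\prod_{j<r}V_j^{d-1}$ turns them into polynomials of degree less than $d^r$ in $Z$, and of total degree at most $2d^r$. Hence, for $\zeta\in\KK$ at which these $V_j(s,\cdot)$ do not vanish, and for $\lambda_a\in\QQ$ not all zero,
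\begin{equation}\label{eq:root}
\sum_a\lambda_aM_a(s;\zeta)=0\quad\Longrightarrow\quad H(\zeta)\leq2d^rH_\Gamma.
\end{equation}
The same holds with $s'$ in place of $s$.

\section{Discriminant bounds for PCF maps}\label{sec:disc}

In this section $t$ is admissible of degree $D\geq3$, and $z_{i,j}=z_{i,j}(t)$. A power basis for $\QQ(t)$ may have height of order $D$. The critical orbits provide a basis of much smaller height, which we find using the B\'ezoutian of a complete intersection (compare~\cite{SS}).

\begin{lemma}\label{lem:basis}
There are an integer $\ell$ with $\log_dD\leq\ell\leq C\log D$, and a basis $\beta_1,\dots,\beta_D$ for $\QQ(t)$ over $\QQ$ consisting of monomials in the coordinates of $t$ and the $z_{i,j}$ with $j\leq\ell$, such that
\[h(1:\beta_1:\cdots:\beta_D)\leq C\log D.\]
\end{lemma}

\begin{proof}
Let $r$ be minimal with $d^r>D$, and set $k=r+k_0+1$ and $\ell=k+r$. For each $i$ there is a non-trivial relation $\sum_a\lambda_{i,a}M_a(t;z_{i,k})=0$ over $\QQ$. By~\eqref{eq:root} and Lemma~\ref{lem:growth}, these relations do not all hold along any curve in $\cT$ through $t$.

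Consider the affine space with coordinates $X=(X_1,\dots,X_n)$ consisting of a point $s\in\mathbb{A}^m$ and variables $Z_{i,j}$ for $1\leq j\leq\ell$, and write $Z_{i,0}$ for the coordinate $c_i$ of $s$. Near the point $\xi=(t,(z_{i,j}))$, the $n-m$ polynomials
\[U_s(Z_{i,j})-Z_{i,j+1}V_s(Z_{i,j}),\qquad 0\leq j<\ell,\]
cut out a graph over an open subset of $\mathbb{A}^m$. On this graph, $\xi$ is an isolated common zero of the equations of $\cT$ and the polynomials $\sum_a\lambda_{i,a}\prod_jZ_{i,k+j}^{a_j}$, and hence of $m$ general $\QQ$-linear combinations of these. We thus have $E_1,\dots,E_n\in\QQ[X]$ with $\xi$, and therefore each conjugate of $\xi$, as an isolated common zero. The quantity $d_\nu=\sum_l\deg_{X_\nu}E_l$ is $O(\log D)$ for the $m$ coordinates of $s$, and is $O(1)$ for each of the remaining $O(\log D)$ variables.

Changing one variable at a time, write
\[E_l(X)-E_l(Y)=\sum_\nu E_{l,\nu}(X,Y)(X_\nu-Y_\nu),\]
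and let $\Theta(X,Y)=\det(E_{l,\nu})$, so that $\deg_{X_\nu}\Theta\leq d_\nu$. For a conjugate $\eta$ of $\xi$, let $R_\eta$ be the localization of $\Qbar[Y]/(E_1,\dots,E_n)$ at $\eta$, a non-zero Artinian ring. We have $E_l(Y)=\sum_\nu E_{l,\nu}(\eta,Y)(Y_\nu-\eta_\nu)$. When one regular sequence $E$ is expressed in this way in terms of another $Y-\eta$ of the same length, the determinant generates the ideal quotient $(E):(Y-\eta)$ modulo $(E)$~\cite[Corollary~2.3.10]{BH}. So $\Theta(\eta,Y)$ generates the socle of $R_\eta$, and is non-zero there. On the other hand, Cramer's rule shows that every $Y_\nu-\eta_\nu$ annihilates $\Theta(\eta,Y)$ modulo $(E)$, so that $\Theta(\eta,Y)$ is zero in $R_{\eta'}$ for $\eta'\neq\eta$.

The $D$ polynomials $\Theta(\eta,Y)$ are therefore linearly independent. If $\mu$ runs over the monomials in $X$ which occur in $\Theta$, it follows that the matrix $(\mu(\eta))$ has rank $D$, and so the $\mu(\xi)$ span $\QQ(t)$. A basis chosen among them has height at most $\sum_\nu d_\nu h(\xi_\nu)$, which is $O(\log D)$ by~\eqref{eq:bounded}.
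\end{proof}

Call a prime $\fp$ of $\QQ(t)$ \emph{good} if it is unramified over $\QQ$, the point $t$ is integral at $\fp$, and $V_t(z_{i,j})$ is a unit at $\fp$ for all $i$ and all $j\leq\ell$. The $z_{i,j}$ with $j\leq\ell$ are then integral at $\fp$. The \emph{weight} of a set of primes above a rational prime $p$ is the sum of their local degrees, divided by $D$.

\begin{proposition}\label{prop:disc}
Let $t$ be admissible of degree $D\geq3$.
\begin{enumerate}
\item\label{it:disc} We have $\log|\disc\QQ(t)|\leq CD\log D$.
\item\label{it:prime} There is a prime $p\leq C\log D$ above which the good primes have weight at least $1/2$.
\item\label{it:cluster} For any prime $p$ and any $n\geq1$, the good primes above $p$ whose residue degree divides $n$ have weight at most $Cp^{mn}D^{-1/(m+1)}\log D$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\mathfrak{a}$ be the fractional ideal generated by $1,\beta_1,\dots,\beta_D$, and let $I$ be the index of $\sum\ZZ\beta_j$ in $\mathfrak{a}$. With $\iota$ running over the complex embeddings of $\QQ(t)$,
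\[I\cdot\Nm\mathfrak{a}\cdot|\disc\QQ(t)|^{1/2}=|\det(\iota\beta_j)|\leq D!\prod_\iota\max\{1,|\iota\beta_1|,\dots,|\iota\beta_D|\}.\]
The last product, divided by $\Nm\mathfrak{a}$, is $\exp(Dh(1:\beta_1:\cdots:\beta_D))$. So
\begin{equation}\label{eq:index}
\log I+\tfrac12\log|\disc\QQ(t)|\leq CD\log D,
\end{equation}
which proves~\eqref{it:disc}.

Consider the sum of $e(\fp)\log\Nm\fp$ over the primes which are not good, where $e(\fp)$ is the ramification index. The ramified primes contribute at most $2\log|\disc\QQ(t)|$. The others contribute at most $Dh(t)+2D\sum_{i}\sum_{j\leq\ell}h(V_t(z_{i,j}))$. So the sum is $O(D\log D)$. If the good primes have weight less than $1/2$ above every $p\leq x$, we obtain $\sum_{p\leq x}\log p=O(\log D)$, and Chebyshev's estimate gives~\eqref{it:prime}.

For~\eqref{it:cluster}, let $S$ be the set of primes in question and $\theta$ its weight, and let $T\geq1$ be an integer. Writing $\cO$ for the ring of integers of $\QQ(t)$, the ideal $\mathfrak{a}$ is trivial at $S$, so it surjects onto $R=\prod_{\fp\in S}\cO/\fp^T$, a ring of order $p^{T\theta D}$. In a finite ring the inverse of a unit is one of its powers, so the images of the $\beta_j$ lie in the subring $R'$ generated by the coordinates of $t$. Each such coordinate $x$ satisfies $(x^{p^n}-x)^T=0$ in $R$, and so $R'$ has order at most $p^{T(p^nT)^m}$. Since $[R:R']\leq I$, we deduce from~\eqref{eq:index} that
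\[\theta D\leq(p^nT)^m+CT^{-1}D\log D.\]
Now take $T=\lceil D^{1/(m+1)}\rceil$.
\end{proof}

\section{An auxiliary function}\label{sec:aux}

Let $\cO_p$ be the valuation ring of $\Qbar_p$, and write $t^q$ for the coordinatewise power of $t$.

\begin{lemma}\label{lem:aux}
There is a constant $\kappa\geq 1$ with the following property. Let $q>1$ be a power of a prime $p$, and let $r,T\geq1$ be integers with $d^r\geq(qrT)^\kappa$. Then there are $\epsilon_{a,b}\in\{0,\pm1\}$, not all zero, such that
\[P(t,t';Z,W)=\sum_{a,b}\epsilon_{a,b}M_a(t;Z)M_b(t';W)\]
satisfies $P(t,t';z,w)\in p^T\cO_p$ whenever $t,t'\in\cO_p^m$ and $z,w\in\cO_p$ are such that
\[t'\equiv t^q,\qquad w\equiv z^q\pmod{p\cO_p},\]
and $V_t(f_t^j(z))$ is a unit for $0\leq j<r$.
\end{lemma}

\begin{proof}
Write $(t',w)=(t^q,z^q)+px$ with $x\in\cO_p^{m+1}$, and put
\[z_j=f_t^j(z),\qquad w_j=f_{t'}^j(w),\qquad y_j=V_t(z_j)^{-1}.\]
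All polynomials below have integer coefficients and variables among $t$, $x$, the $z_j$, and the $y_j$. They will not depend on the values which these variables take.

Let $I_\lambda$ be the set of series $\sum_{n\geq1}p^nQ_n$ in which $Q_n$ is a polynomial of degree at most $\lambda n$. This set is closed under sums, products, and $\gamma\mapsto(1+\gamma)^{-1}-1$. Multiplication by a polynomial of degree at most $\mu$ maps $I_\lambda$ into $I_{\lambda+\mu}$.

We claim that, for $j<r$, the difference $w_j-z_j^q$ is given by an element of $I_{\lambda_j}$, where $\lambda_j=(j+1)(d+2)q$. This is clear for $j=0$, so assume it for some $j$. Since $U_t(Z)$ and $V_t(Z)$ have total degree at most $d$ in $(t,Z)$, expanding gives
\[U_{t'}(w_j)=U_t(z_j)^q+\alpha,\qquad V_{t'}(w_j)=V_t(z_j)^q+\beta,\]
with $\alpha,\beta\in I_{\lambda_j+dq}$. Hence
\[w_{j+1}=(z_{j+1}^q+\alpha y_j^q)(1+\beta y_j^q)^{-1}\in z_{j+1}^q+I_{\lambda_j+(d+2)q},\]
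proving the claim.

Modulo $p^T$, then, each product $M_a(t;z)M_b(t';w)$ is given by a polynomial of degree at most some $E=O(qr^2T)$. Multiplying by the unit $\prod_{j<r}V_t(z_j)^E$ eliminates the $y_j$, and leaves a polynomial of degree $O(qr^3T)$ in $t,x,z_0,\dots,z_r$. Give $z_j$ the weight $r+1-j$, and the other variables weight $1$. The relation
\[U_t(z_j)-z_{j+1}V_t(z_j)=0\]
is monic of degree $d$ in $z_j$, and none of its terms has greater weight than $z_j^d$. Dividing by these relations for $j=0,\dots,r-1$ in turn, we reach a polynomial $R_{a,b}$ of weight at most some $E'=O(qr^4T)$, which has degree less than $d$ in each of $z_0,\dots,z_{r-1}$.

The $d^{2r}$ polynomials $R_{a,b}$ together involve at most $d^r(E'+1)^{2m+2}$ monomials. If $\kappa$ is large enough, then $d^r>T(E'+1)^{2m+2}\log_2p$, and so two of the $2^{d^{2r}}$ subsums of the $R_{a,b}$ agree coefficientwise modulo $p^T$. Their difference gives the $\epsilon_{a,b}$.
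\end{proof}

\section{Linked maps}\label{sec:linked}

Let $f,g\in\CC(z)$ have degree $d$. We say that $f$ and $g$ are \emph{$(B,J)$-linked} if there are non-constant meromorphic functions $x$ and $y$ on a compact Riemann surface such that, with $x_j=f^j\circ x$ and $y_j=g^j\circ y$, the field $E_j=\CC(x_j,y_j)$ has degree at most $B$ over both $\CC(x_j)$ and $\CC(y_j)$ for all $0\leq j\leq J$.

This is a finite version of the intertwining relation, whose classes are of bounded size for polynomials by Favre and Gauthier~\cite[Theorem~3.46]{FG}. The arguments below are also related to work of Zieve and M\"uller~\cite{ZM} and of Pakovich~\cite{Pak} on decompositions of iterates. We need $J$ to be only logarithmic in $B$, and we achieve this by exploiting a long critical orbit.

The \emph{depth} of a point is the least $l\geq0$ for which it has the form $f^l(c)$ with $c$ critical, and is infinite if there is no such $l$. Say that $f$ is \emph{$J$-long} if it has a critical point $c$ such that $f^l(c)$ has depth $l$ for all $0\leq l\leq2J$. This holds as soon as some point has finite depth at least $2J$, and so it holds if the union of the critical orbits has more than $2J(2d-2)$ elements.

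\begin{lemma}\label{lem:long}
Let $f$ be $J$-long, with $c$ as above. Let $1\leq l\leq j\leq J$, and let $b=f^l(c)$.
\begin{enumerate}
\item\label{it:deg} The local degree of $f^j$ at each point of $f^{-j}(b)$ is at most $2^{2d-2}$.
\item\label{it:crit} If $z\in f^{-j}(b)$ is critical for $f^j$, then $f^n(z)$ is critical for $f$ for some $0\leq n\leq j-l$.
\item\label{it:few} At most $2d-2$ points of $f^{-l}(b)$ have depth at most $J$.
\end{enumerate}
\end{lemma}

\begin{proof}
The points $b,f(b),\dots,f^J(b)$ have distinct depths, so $b$ is not periodic of period at most $J$. If $f^j(z)=b$, the points $z,\dots,f^{j-1}(z)$ are therefore distinct. The product of the local degrees of $f$ at distinct points is at most $2^{2d-2}$, which gives~\eqref{it:deg}. Part~\eqref{it:crit} holds because $b$ has depth $l$. Finally, for each critical point $c'$ there is at most one $n\leq J$ with $f^{l+n}(c')=b$, which gives~\eqref{it:few}.
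\end{proof}

Suppose now that $f$ and $g$ are $(B,J)$-linked. Let $X_j$ be the curve with function field $E_j$, and let $n_j=[E_0:E_j]$. For $j\leq J$ we have
\[d^j/B\leq n_j\leq Bd^j\qquad\text{and}\qquad n_{j+1}\leq d^2n_j.\]
The curve $X_0$ has genus at most $(B-1)^2$, so the ramification divisors of $x$ and $y$ on $X_0$ have degree at most $2B^2$. The next two lemmas are stated for $f$ and $x$, and apply equally to $g$ and $y$.

\begin{lemma}\label{lem:branch}
Suppose that $\CC(x_i)\subseteq E\subseteq E_0$ and $[E_0:E]>2B^2$. Then the curve $X$ with function field $E$ has genus at most $1$, and $x_i:X\to\mathbb{P}^1$ is branched only over critical values of $f^i$.
\end{lemma}

\begin{proof}
The first claim follows from the Riemann--Hurwitz formula for $X_0\to X$. If $x_i:X\to\mathbb{P}^1$ is branched over $b$, then the ramification divisor of $f^i\circ x$ on $X_0$ has degree at least $[E_0:E]>2B^2$ above $b$. This cannot all come from $x$, so $b$ is a critical value of $f^i$.
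\end{proof}

Set $C_1=(2d-2)2^{2d-2}$ and $B_0=2d^3C_1^2$.

\begin{lemma}\label{lem:index}
Suppose that $f$ is $J$-long, that $j\leq J$, and that $d^j>2B^4$. If $i\geq 0$ satisfies $[E_0:\CC(x_i)]>2n_j$, then $[E_j(x_i):E_j]\leq C_1$.
\end{lemma}

\begin{proof}
We may assume that $l=j-i\geq1$. Let $X$ be the curve with function field $E=E_j(x_i)$, and let $\phi:X\to X_j$ be the natural map, of degree $\mu$. Then $f^l\circ x_i=x_j\circ\phi$, and by hypothesis $x_i$ has degree greater than $2\mu$ on $X$. Comparing degrees gives $2d^l<[E_j:\CC(x_j)]\leq B$, so that $\mu\leq d^l\leq B$. Hence $[E_0:E]\geq d^j/B^2>2B^2$, and Lemma~\ref{lem:branch} applies to $X$. In particular, the ramification divisor of $\phi$ has degree at most $2\mu$.

Let $b=f^l(c)$. Suppose that $x_j:X_j\to\mathbb{P}^1$ is unramified above $b$. Then at each point of $X$ where $x_i=c$, the local degree of $\phi$ is at least twice that of $x_i$. These points contribute at least $\deg x_i>2\mu$ to the ramification of $\phi$, which is impossible. So $x_j$ ramifies at some $v\in X_j$ above $b$.

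At each $u\in\phi^{-1}(v)$ the map $f^l\circ x_i$ ramifies. Either $x_i(u)$ is critical for $f^l$, and hence for $f$ by Lemma~\ref{lem:long}\eqref{it:crit}, or else $x_i$ ramifies at $u$, and then $x_i(u)$ is a critical value of $f^i$. In both cases $x_i(u)$ lies in the set $S$ of points of $f^{-l}(b)$ with depth at most $J$.

Now take a general point $v'$ close to $v$. Since $x_i$ generates $E$ over $E_j$, it takes $\mu$ distinct values on $\phi^{-1}(v')$. These values are solutions of $f^l(z)=x_j(v')$ lying close to $S$. By parts~\eqref{it:deg} and~\eqref{it:few} of Lemma~\ref{lem:long}, there are at most $C_1$ such solutions.
\end{proof}

\begin{lemma}\label{lem:reduce}
Let $f$ and $g$ be $J$-long and $(B,J)$-linked. If $J'\geq 0$ and $d^J>2d^{J'+1}B^6$, then $f$ and $g$ are $(B_0,J')$-linked.
\end{lemma}

\begin{proof}
Let $j_0$ be minimal with $d^{j_0}>2B^4$, and put $n=n_{j_0}$, so that $B\leq n\leq2dB^5$. Choose $i,i'\geq0$ such that $[E_0:\CC(x_i)]$ and $[E_0:\CC(y_{i'})]$ both lie in $(2n,2dn]$. We show that $x_i$ and $y_{i'}$ provide the required link.

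Given $0\leq l\leq J'$, let $j\leq J$ be maximal with $n_j\leq d^ln$. Since $n_J\geq d^J/B>d^ln$, we have $j_0\leq j<J$, and so $n_j>d^{l-2}n$. Lemma~\ref{lem:index} shows that $x_{i+l}$ and $y_{i'+l}$ each have degree at most $C_1$ over $E_j$. The field $\CC(x_{i+l},y_{i'+l})$ therefore has index at least $d^{l-2}n/C_1^2$ in $E_0$. Its subfields $\CC(x_{i+l})$ and $\CC(y_{i'+l})$ have index at most $2d^{l+1}n$ in $E_0$, and the ratio of these two bounds is $B_0$.
\end{proof}

\begin{proposition}\label{prop:count}
There is a constant $J_0$ such that, for any $f$, the $J_0$-long maps $g$ which are $(B_0,J_0)$-linked to $f$ fall into at most $C$ conjugacy classes.
\end{proposition}

\begin{proof}
Fix $j_1$ with $d^{j_1}>2B_0^3$, and let $J_0=j_1+j$, where the constant $j\geq4$ will be chosen below. By Lemma~\ref{lem:branch}, the cover $x_{j_1}:X_{j_1}\to\mathbb{P}^1$, of degree at most $B_0$, is branched only over the critical values of $f^{j_1}$. There are boundedly many such covers up to isomorphism. Replacing $(x,y)$ by $(x_{j_1},y_{j_1})$, we may therefore regard $X_0$ and $x$ as fixed, and we still have a $(B_0,j)$-link.

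Let $c$ be a critical point witnessing that $g$ is $J_0$-long, let $0\leq l\leq3$, and let $b=g^{j-l}(c)$. By parts~\eqref{it:deg} and~\eqref{it:crit} of Lemma~\ref{lem:long}, the ramification of $g^j$ above $b$ is bounded independently of $j$. So the ramification divisor of $g^j\circ y$ on $X_0$ has degree at most $C_2$ above $b$, for a constant $C_2$ independent of $j$. Choose $j$ with $d^j>B_0C_2$. We have $g^j\circ y=y_j\circ\phi$, where $\phi:X_0\to X_j$ has degree $n_j>C_2$, and so $y_j:X_j\to\mathbb{P}^1$ is unramified above $b$. If $g^l(y(u))=c$, then $g^j\circ y$ ramifies at $u$, so $\phi$ does as well, and hence so does $x_j\circ\phi=f^j\circ x$. All such points $u$ thus lie in the ramification locus $\Sigma$ of $f^j\circ x$, which is a set of bounded size not depending on $g$.

As $c$ does not have period $1$ or $2$, we may conjugate $g$, changing $y$ accordingly, so that $c=0$, $g(1)=0$, and $g(\infty)=1$. The fibres of $y$ and of $g\circ y$ above $0$, $1$, and $\infty$ now lie in $\Sigma$. These two functions have bounded degree, and a function is determined by its divisor and one point at which it equals $1$. So there are boundedly many possible pairs $(y,g\circ y)$, and each determines $g$.
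\end{proof}

\section{Congruences between conjugates}\label{sec:cong}

We now combine the last two sections. By Proposition~\ref{prop:count}, there is a constant $N$ such that for each $t\in\cT(\Qbar)$ the set
\[\mathcal{L}(t)=\{t'\in\cT(\Qbar):f_{t'}\text{ is $J_0$-long and $(B_0,J_0)$-linked to }f_t\}\]
has fewer than $N$ elements.

\begin{proposition}\label{prop:cong}
There is a $\delta_1>0$ such that the following holds for every admissible $t$ of sufficiently large degree $D$. Let $\Omega$ be the Galois closure of $\QQ(t)$, let $t'$ be a conjugate of $t$, and let $q$ be a power of a prime $p$ with $1<q\leq D^{\delta_1}$. Suppose that a proportion at least $D^{-\delta_1}$ of the primes $\fP\mid p$ of $\Omega$ lie above a good prime of $\QQ(t)$ and satisfy $t'\equiv t^q$ modulo $p$ in the local ring at $\fP$. Then $t'\in\mathcal{L}(t)$.
\end{proposition}

\begin{proof}
Put $r=\lfloor\varepsilon\log_dD\rfloor$ and $J=7r$. By Lemma~\ref{lem:orbit}, we may fix $0<\varepsilon<1/(50m)$ so that $f=f_t$ and $g=f_{t'}$ are $J$-long once $D$ is large. By Lemma~\ref{lem:reduce}, it then suffices to show that $f$ and $g$ are $(d^r,J)$-linked.

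Let $\delta_1=\varepsilon/(3\kappa)$ and $T=\lceil r^2D^{\delta_1}\rceil$. For large $D$ we have $(qrT)^\kappa\leq d^r$, so Lemma~\ref{lem:aux} provides a function $P$. We claim that
\begin{equation}\label{eq:vanish}
P(t,t';z_{i,n}(t),z_{i,n}(t'))=0\qquad\text{for all $i$ and all }0\leq n\leq24r.
\end{equation}
Note that $25r\leq\ell$. At each prime $\fP$ in the hypothesis we have $z_{i,n}(t')\equiv z_{i,n}(t)^q$ modulo $p$, by induction on $n$, and so the left side of~\eqref{eq:vanish} is divisible by $p^T$ at $\fP$. If it were non-zero, its height would be at least $D^{-\delta_1}T\log p\geq r^2\log2$. But it is a signed sum of at most $d^{2r}$ monomials, with exponents less than $d$, in $2r$ numbers of bounded height. Its height is therefore $O(r)$, and the claim follows.

Let $\Delta=4d^{25r}$, and let $Y\subseteq\cT^2$ be cut out by all polynomials over $\QQ$ of degree at most $\Delta$ which vanish at $(t,t')$. Since $(C\Delta)^{2m}<D$, the point $(t,t')$ is not isolated in $Y$. Let $\Gamma\subseteq Y$ be an irreducible curve through it, with notation as in Section~\ref{sec:heights}.

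For $j\geq0$, let $P_j$ be the polynomial obtained from $P(s,s';f_s^j(Z),f_{s'}^j(W))$ on multiplying by $\prod_{l=j}^{j+r-1}(V_l(s,Z)V_l(s',W))^{d-1}$. It has total degree at most $4d^{j+r}$ in $(s,s',Z,W)$. By the linear independence of the $M_a$, it is a non-zero polynomial in $(Z,W)$ at every point of $\cT^2$. So for $j\leq J$, the element $P_j\in\KK[Z,W]$ has degree at most $\Delta_1=4d^{8r}$ and height at most $\Delta_1H_\Gamma$. Take $k=17r$. By Lemma~\ref{lem:growth} there is an $i$ for which $\zeta=z_{i,k}(s)$ and $\zeta'=z_{i,k}(s')$ satisfy
\begin{equation}\label{eq:large}
\max\{H(\zeta),H(\zeta')\}>2\Delta_1^2H_\Gamma.
\end{equation}
After clearing denominators, the relations~\eqref{eq:vanish} have degree at most $\Delta$, and so they hold on $\Gamma$. Thus $P_j(\zeta,\zeta')=0$ for $0\leq j\leq J$.

Let $Q$ be the greatest common divisor of $P_0,\dots,P_J$ in $\KK[Z,W]$, and suppose that $Q(\zeta,\zeta')\neq0$. For general $\lambda_j\in\QQ$, the polynomials $P_0/Q$ and $(\sum\lambda_jP_j)/Q$ are coprime and vanish at $(\zeta,\zeta')$. They have degree at most $\Delta_1$ and height at most $\Delta_1H_\Gamma$. Their resultants with respect to $W$ and $Z$ are non-zero polynomials of height at most $2\Delta_1^2H_\Gamma$, vanishing at $\zeta$ and $\zeta'$ respectively. This contradicts~\eqref{eq:large}, and so $Q(\zeta,\zeta')=0$.

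Choose a place of $\KK$ centred at $(t,t')$, and scale $Q$ to be primitive there. By Gauss's Lemma, the reduction of $Q$ is a non-zero common factor of the specializations of $P_0,\dots,P_J$ at $(t,t')$, and it vanishes at $\xi=(z_{i,k}(t),z_{i,k}(t'))$. The denominators which we cleared do not vanish at $\xi$. Hence there is an irreducible plane curve $X$ through $\xi$ on which
\begin{equation}\label{eq:curve}
P(t,t';f^j(Z),g^j(W))=0\qquad\text{for }0\leq j\leq J.
\end{equation}

Suppose that $X$ is the line $Z=z_{i,k}(t)$. Choose $b$ so that the $\epsilon_{a,b}$ are not all zero. Taking $j=0$ in~\eqref{eq:curve}, the linear independence of the $M_b(t';W)$ gives
\[\sum_a\epsilon_{a,b}M_a(t;z_{i,k}(t))=0.\]
The same relation holds for $t'$, since $t'$ is a conjugate of $t$. Both relations have degree at most $\Delta$, so both hold on $\Gamma$, and then~\eqref{eq:root} contradicts~\eqref{eq:large}. By symmetry, $X$ is not the line $W=z_{i,k}(t')$ either.

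The coordinate functions $x$ and $y$ on $X$ are therefore non-constant. By~\eqref{eq:curve}, each pair $(f^j\circ x,g^j\circ y)$ with $j\leq J$ is a zero of the specialization of $P_0$, a non-zero polynomial of degree less than $d^r$ in each variable. So $f$ and $g$ are $(d^r,J)$-linked.
\end{proof}

\section{Frobenius classes}\label{sec:frob}

The main result of this section is that a bounded power of any small Frobenius element moves an admissible point in many different ways, as that element varies in its conjugacy class. By a Frobenius element at $p$ we mean an element of a decomposition group at $p$ in $\Gal(\Qbar/\QQ)$ which induces $x\mapsto x^p$ on the residue field.

\begin{lemma}\label{lem:frob}
There is a $\delta_2>0$ such that the following holds for every admissible $t$ of sufficiently large degree $D$. Let $p$ be as in Proposition~\ref{prop:disc}\eqref{it:prime}, let $\sigma$ be a Frobenius element at $p$, and let $\nu\geq1$ satisfy $p^\nu\leq D^{\delta_2}$. Then, for some $1\leq j\leq N$,
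\[\#\{\tau\sigma^{\nu j}\tau^{-1}(t):\tau\in\Gal(\Qbar/\QQ)\}>D^{\delta_2}.\]
\end{lemma}

To apply this we need to bound conjugacy classes in extensions of type $e$. The following lemma will allow us to do so in terms of discriminants.

\begin{lemma}\label{lem:group}
Let $G$ be a finite group acting faithfully and transitively on a set $X$. Let $A$ be an abelian normal subgroup with centralizer $G_0$, and suppose that $G/G_0$ is abelian. Then each $\rho\in G\setminus G_0$ fixes at most half of the points of $X$.
\end{lemma}

\begin{proof}
The map $\psi(a)=a^{-1}\rho a\rho^{-1}$ is a non-trivial endomorphism of $A$. It commutes with conjugation by $G$, since $G/G_0$ is abelian. So $\psi(A)$ is a non-trivial normal subgroup of $G$, and therefore has no fixed point in $X$. If $\rho$ fixes $x$, then it fixes $ax$ exactly when $\psi(a)$ fixes $x$, and this condition defines a proper subgroup of $A$. Thus $\rho$ fixes at most half of each $A$-orbit.
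\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} assuming Lemma~\ref{lem:frob}]
We first bound $[L(t):L]$ for an admissible point $t$ of large degree $D$. In this part of the proof, constants may depend on $K$ and $e$ as well as $d$. Put $n=[K:\QQ]$ and $M=K(t)\cap L$, so that $[K(t):M]=[L(t):L]$. Let $G$ be the image of $\Gal(L/K)$ in the group of permutations of the set $X$ of $K$-embeddings $M\to L$. Let $A\subseteq G$ be generated by the $e$th powers, and let $G_0$ be its centralizer. Since $L/K$ has type $e$, the group $A$ is abelian, and $G/G_0$ is the Galois group of an abelian extension $F/K$ of exponent dividing $e$.

Take $\nu=e\cdot n!$. As $p\leq C\log D$, we have $p^\nu\leq D^{\delta_2}$ for large $D$, and Lemma~\ref{lem:frob} supplies an integer $j$. Every conjugate of $\sigma^{n!}$ fixes $K$ pointwise, so every conjugate of $\sigma^{\nu j}$ acts on $X$ as an element of $A$. These conjugates fall into at most $n$ conjugacy classes of $\Gal(\Qbar/K)$, and so they have at most $n[G:G_0]$ distinct restrictions to $M$. Each restriction extends to $K(t)$ in $[L(t):L]$ ways. Therefore
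\begin{equation}\label{eq:final}
D^{\delta_2}<n\,[F:K]\,[L(t):L].
\end{equation}

To estimate $[F:K]$, let $S$ be the set of primes of $K$ which ramify in $F$. An inertia group in $G$ at $\fl\in S$ is not contained in $G_0$, so by Lemma~\ref{lem:group} it has at most $\frac34[M:K]$ orbits on $X$. The exponent of $\fl$ in the discriminant of $M/K$ is at least $[M:K]$ minus the number of these orbits, and so
\[\frac14\sum_{\fl\in S}\log\Nm\fl\leq\frac{\log|\disc M|}{[M:K]}.\]
The root discriminant of $M$ is at most that of $K(t)$, which is at most the product of those of $K$ and $\QQ(t)$. So the right side is $O(\log D)$, by Proposition~\ref{prop:disc}\eqref{it:disc}. Since at most $n$ primes of $K$ lie above each rational prime, we obtain $\#S=O(\log D/\log\log D)$. By local class field theory, each inertia group of $F/K$ has order at most $[K_\fl^\times:(K_\fl^\times)^e]\leq e^{n+2}$. These groups generate a subgroup of $\Gal(F/K)$ whose index is at most the narrow class number of $K$. Hence
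\[[F:K]\leq\exp\big(O(\log D/\log\log D)\big).\]
Together with~\eqref{eq:final}, this gives a constant $c>0$ such that
\begin{equation}\label{eq:admissible}
[L(t):L]\geq c\,[\QQ(t):\QQ]^{\delta_2/2}
\end{equation}
for all admissible $t$. If $L=\Kab$, we may take $e=1$, so that $F=K$, and then $c$ depends only on $d$ and $n$.

Now let $f$ be as in the theorem. By Thurston's rigidity theorem~\cite{DH}, only finitely many such classes of degree $d$ have at most four post-critical points, and these are accounted for by decreasing $c$. So suppose that $f$ has at least five. By a theorem of I.~N.~Baker~\cite{INBaker}, a rational map of degree at least $2$ has a cycle of each exact period $l\geq4$. At most $2d-2$ cycles meet the critical orbits of $f$, so some cycle of period $l\leq2d+2$ avoids them. Move a point of this cycle to $\infty$, and two distinct critical points of $g=f^l$ to $0$ and $1$. This gives an admissible point $t$, for the degree $d^l$, with $[f_t]=[g]$.

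The degree of $\QQ(t)$ over $\QQ([g])$ is bounded in terms of $d$. So is that of $\QQ([f])$ over $\QQ([g])$, because $g$ has boundedly many $l$th compositional roots. Indeed, such a root commutes with $g$, and so maps the set of fixed points of $g^{2d+1}$ to itself. It is determined by its restriction to this set, which has at least $2d+1$ elements and bounded size. Thus
\[[L([f]):L]\geq[L([g]):L]\geq C^{-1}[L(t):L],\qquad[\QQ(t):\QQ]\geq C^{-1}[\QQ([f]):\QQ].\]
The inequality in the theorem follows from~\eqref{eq:admissible}, applied in the finitely many degrees $d^l$. Finally, a bound on $[L([f]):L]$ now bounds $[\QQ([f]):\QQ]$, which leaves finitely many classes by~\cite{BIJL}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:frob}]
Choose $\delta_2>0$ with $N\delta_2<\min\{\delta_1,(m+1)^{-2}\}$, and suppose that each of the $N$ sets has at most $D^{\delta_2}$ elements. Let $\Omega$ be the Galois closure of $\QQ(t)$, and let $\fP$ be a prime of $\Omega$ at which $\sigma$ is a Frobenius element. By the choice of $p$, the prime $\tau\fP$ lies above a good prime of $\QQ(t)$ for at least half of the $\tau\in\Gal(\Omega/\QQ)$. Among these $\tau$, the pigeonhole principle gives a subset $\Sigma$, of density at least
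\[\theta=\tfrac12D^{-N\delta_2}\]
in $\Gal(\Omega/\QQ)$, on which all of the points $t_j=\tau\sigma^{\nu j}\tau^{-1}(t)$ with $1\leq j\leq N$ are independent of $\tau$.

Let $\tau\in\Sigma$. The completion of $\QQ(t)$ at $\tau\fP$ is unramified over $\QQ_p$, and $\tau\sigma\tau^{-1}$ acts on it as the Frobenius automorphism. So $t_j\equiv t^{p^{\nu j}}$ modulo $p$ at $\tau\fP$. For large $D$ we have $p^{\nu j}\leq D^{\delta_1}$ and $\theta\geq D^{-\delta_1}$, and Proposition~\ref{prop:cong} shows that $t_1,\dots,t_N\in\mathcal{L}(t)$. Hence $t_j=t_{j'}$ for some $j<j'$.

It follows that $\tau\sigma^{\nu(j'-j)}\tau^{-1}$ fixes $t$ for every $\tau\in\Sigma$. The primes of $\QQ(t)$ below these $\tau\fP$ are therefore good primes of residue degree dividing $\nu(j'-j)$, and they have weight at least $\theta$. Proposition~\ref{prop:disc}\eqref{it:cluster} now gives
\[\tfrac12D^{-N\delta_2}\leq CD^{mN\delta_2-1/(m+1)}\log D.\]
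By the choice of $\delta_2$, this is false for large $D$.
\end{proof}

\end{document}
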